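\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ka}{\kappa}
\newcommand{\te}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\td}{t_{\mathrm{dis}}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Exponential mixing and optimal enhanced dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
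We study a passive scalar with small diffusivity $\ka$ carried by an exponentially mixing incompressible flow. Its dissipation time is known to be $O(|\log\ka|^2)$ and is expected to be of order $|\log\ka|$. Using a Gaussian approximation of the kind employed in averaging, we prove that the order is $|\log\ka|$ whenever the velocity gradient is H\"older continuous. For Lipschitz velocities this is false: we construct a time periodic, exponentially mixing Lipschitz field on $\bbT^4$ whose dissipation time is at least $c|\log\ka|^2/\log|\log\ka|$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

Stirring speeds up diffusion because it carries a scalar to small scales, where diffusion acts quickly. The steady incompressible flows which have this effect were characterized in \cite{CKRZ}. Its strength is measured, following \cite{FW}, by the dissipation time, i.e. the time after which the $L^2$-norm of every mean zero scalar has dropped by a fixed factor. For Lipschitz flows this time is at least of order $|\log\ka|$, where $\ka$ is the diffusivity (see, for instance, \cite{Se}).

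This paper deals with the equation
\begin{equation}\label{1.1}
\partial_t\te+u\cdot\nabla\te=\ka\Delta\te
\end{equation}
when the flow of the divergence free field $u$ is exponentially mixing. Such a flow brings a scalar to the diffusive scale $\sqrt\ka$ in a time of order $|\log\ka|$, and so one expects the dissipation time to have this order. The best general upper bound we know of is $O(|\log\ka|^2)$, due to Coti Zelati, Delgadino and Elgindi \cite{CDE} and to Feng and Iyer \cite{FI}. Whether the square can be removed has been an open problem (see the discussions in \cite{FI}, \cite{CCIM}, \cite{CIS} and \cite{ELM}). It belongs to the wider question of what follows from exponential mixing alone, for which see \cite{DKR} and \cite{Ma}.

The order $|\log\ka|$ has been obtained when the dynamics is known in detail: for Anosov maps with noise \cite{FNW}, contact Anosov flows \cite{TZw}, some random flows \cite{BBP}, \cite{CIS} and a piecewise linear time periodic flow \cite{ELM}. These proofs use the structure of the system at hand and not just its mixing rate. In the opposite direction, \cite{CIRS} exhibits a $\ka$-dependent family of exponentially mixing fields, bounded only in $C^0$, which do not enhance dissipation at all.

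We show that the answer depends on the regularity of $u$. If $\nabla u$ is H\"older continuous then exponential mixing does imply that the dissipation time is of order $|\log\ka|$. If $u$ is only Lipschitz, which is the setting of the general bound above, then the exponent $2$ cannot be lowered, even for a single time periodic field.

The method has a parallel in averaging. In \cite{Ki}, which develops the scheme of Khasminskii \cite{Kh}, fluctuations of a slow motion are found in three steps. The slow variable is frozen in the right hand side of the equation, the frozen process is approximated by martingales with a Gaussian limit, and the error caused by freezing is estimated. A similar freezing is possible for a particle diffusing according to (\ref{1.1}). Let $X(t)$ be its position, $\Phi_t$ the flow of $u$ and $Y(t)=\Phi_t^{-1}X(t)$. On a torus, and for smooth $u$,
\begin{equation}\label{1.8}
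dY=\sqrt{2\ka}\,\big(D\Phi_t(Y)\big)^{-1}\circ dW,
\end{equation}
so that $Y$ is a slow motion, and freezing $Y$ on the right gives a Gaussian martingale. On fixed time intervals such an averaging of (\ref{1.1}) is known (see \cite{Kr} and \cite{KS}). We carry it to times of order $|\log\ka|$, uniformly over all initial scalars in $L^2$. What removes the extra logarithm is that the characteristic function of a centered Gaussian law lies between $0$ and $1$.

The Lipschitz example also rests on averaging. There diffusion turns a frozen coordinate into a fast variable, and a shear which moves the fluid is averaged out for the scalar, as in Taylor dispersion \cite{Ta}.

The results are stated in Section \ref{sec2}. The upper bound is proved in Sections \ref{sec3} and \ref{sec4}, and the example is built in Sections \ref{sec5} and \ref{sec6}. The last section lists what remains open.

\section{Preliminaries and main results}\label{sec2}

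Let $M$ be a closed connected Riemannian manifold of dimension $d$, and denote by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ the norm and the inner product of $L^2(M)$. By a \emph{Lipschitz field} we mean a bounded measurable divergence free vector field $u(t,x)$, $t\geq0$, which is Lipschitz in $x$ uniformly in $t$. Its flow $\Phi_{s,t}$ preserves the volume, and so the operators $U_{s,t}\te=\te\circ\Phi_{s,t}^{-1}$ are unitary. Let $S_{s,t}$ be the solution operator of (\ref{1.1}) from time $s$ to time $t$. It preserves the mean and satisfies
\begin{equation}\label{2.1}
\|\te\|^2-\|S_{s,t}\te\|^2=2\ka\int_s^t\|\nabla S_{s,t'}\te\|^2dt'.
\end{equation}
The dissipation time is
\begin{equation}\label{2.2}
\td(\ka)=\inf\big\{t:\ \|S_{s,s+t}\te\|\leq\tfrac12\|\te\|\ \text{for all $s\geq0$ and all mean zero $\te$}\big\}.
\end{equation}
The letters $C$ and $c$ denote positive constants which do not depend on $\ka$, on time or on the scalar, and which may change from line to line.

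\begin{assumption}\label{ass2.1}
There exist $K,\gamma>0$ such that for all $t\geq s\geq0$ and all mean zero $\vf,\psi\in H^1(M)$,
\begin{equation}\label{2.3}
|\langle U_{s,t}\vf,\psi\rangle|\leq Ke^{-\gamma(t-s)}\|\nabla\vf\|\,\|\nabla\psi\|.
\end{equation}
\end{assumption}

The choice of the function space is immaterial. If correlations decay exponentially for observables in $H^1$, in $C^1$ or in a H\"older class, then they do so in each of these spaces, possibly with a smaller $\gamma$. To see this it suffices to smooth both observables at the scale $e^{-c(t-s)}$ with a small $c$, which changes them by an exponentially small amount in $L^2$.

Fix a finite atlas of charts which take the Riemannian volume to the Lebesgue measure. We say that $\nabla u$ has the modulus of continuity $\om$ if in each chart
\begin{equation}\label{2.4}
|Du(t,x)-Du(t,y)|\leq\om(|x-y|)\quad\text{for all }t\geq0,
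\end{equation}
where $\om$ is nondecreasing and $\om(r)\to0$ as $r\to0$. Without loss of generality $\om(r)\geq r$.

\begin{theorem}\label{thm2.2}
Let $u$ be a Lipschitz field satisfying Assumption \ref{ass2.1} and (\ref{2.4}). Then for all small $\ka$,
\begin{equation}\label{2.5}
c|\log\ka|\leq\td(\ka)\leq C\,\frac{|\log\ka|^2}{|\log\om(\ka^{1/8})|}.
\end{equation}
In particular, if $\nabla u$ is H\"older continuous in $x$ uniformly in $t$, then $\td(\ka)$ is of order $|\log\ka|$ and for all mean zero $\te$,
\begin{equation}\label{2.6}
\|S_{s,t}\te\|\leq2\exp\Big(-\frac{c(t-s)}{|\log\ka|}\Big)\|\te\|.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2.3}
There exists a time periodic Lipschitz field on $\bbT^4$ which satisfies Assumption \ref{ass2.1} and such that for all small $\ka$,
\begin{equation}\label{2.7}
\td(\ka)\geq c\,\frac{|\log\ka|^2}{\log|\log\ka|}.
\end{equation}
\end{theorem}

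Let us indicate where the logarithm is gained. Mixing forces the solutions with and without diffusion to separate within a time $T$ of order $|\log\ka|$. Suppose that on intervals of length $\tau$ the squared distance between them is bounded by a constant times the dissipated energy. Then a fraction of order $\tau/T$ of the energy is lost in time $T$, and so $\td\leq CT^2/\tau$. The choice $\tau=1$ corresponds to the known bound. The Gaussian approximation allows us to take $\tau$ of order $|\log\om(\ka^{1/8})|$.

Theorem \ref{thm2.2} requires no hyperbolicity, stationarity or randomness of $u$. For any uniformly continuous $\nabla u$ it gives $\td(\ka)=o(|\log\ka|^2)$. It can be combined with any theorem on exponential mixing. By \cite{TZh}, for instance, it applies to every smooth mixing volume preserving Anosov flow in dimension three.

\begin{remark}\label{rem2.4}
Let $f$ be an exponentially mixing volume preserving $C^{1+\alpha}$ diffeomorphism of $M$. Consider the pulsed diffusion $\te_{n+1}=e^{\ka\Delta}(\te_n\circ f^{-1})$ of \cite{FNW} and \cite{FI}. Put $\Phi_{s,t}=f^{[t]-[s]}$, where $[\cdot]$ is the integral part, and let the scalar diffuse between integer times. Sections \ref{sec3} and \ref{sec4} apply without change, so its dissipation time is also of order $|\log\ka|$.
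\end{remark}

\section{Gaussian approximation of the slow motion}\label{sec3}

In this section we assume (\ref{2.4}) but no mixing. Set $\sigma=\om(\ka^{1/8})$, so that $\ka^{1/8}\leq\sigma$ and $\sigma\to0$ as $\ka\to0$.

\begin{proposition}\label{prop3.1}
There is $c_0>0$ such that for all small $\ka$, all $0\leq t-s\leq\tau=c_0|\log\sigma|$ and all $\te\in L^2(M)$,
\begin{equation}\label{3.1}
\|S_{s,t}\te-U_{s,t}\te\|^2\leq C\big(\|\te\|^2-\|S_{s,t}\te\|^2\big)+C\ka^{1/3}\|\te\|^2.
\end{equation}
\end{proposition}

We may take $s=0$, and we write $\Phi_t=\Phi_{0,t}$. It is convenient to work with the density of the slow motion (\ref{1.8}), i.e. with $\vt_t=(S_{0,t}\te)\circ\Phi_t$. Let $a=a_t(x)$ be the inner product on covectors dual to the pull back of the metric by $\Phi_t$. On a flat torus $a_t=(D\Phi_t)^{-1}(D\Phi_t)^{-\top}$. Testing (\ref{1.1}) against functions transported by the flow, we see that in each of our charts $\partial_t\vt=\ka\dv(a\nabla\vt)$ in the weak sense. By (\ref{2.1}) the dissipated energy is
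\begin{equation}\label{3.2}
\cD=\|\te\|^2-\|S_{0,t}\te\|^2=2\ka\int_0^t\!\!\int_Ma\nabla\vt\cdot\nabla\vt.
\end{equation}

Let $L$ be a Lipschitz constant of $u$. On a torus Gronwall's inequality gives $|(D\Phi_t)^{\pm1}|\leq e^{Lt}$ and
\[
|D\Phi_t(x)-D\Phi_t(y)|\leq te^{2Lt}\om(e^{Lt}|x-y|).
\]
On $M$ the same computation applies in charts along the trajectory. The contributions of the metric and of the transition maps are absorbed because $\om(r)\geq r$. Hence there is $C_1\geq 1$ such that, with $Q=C_1e^{C_1\tau}$, for all times in $[0,\tau]$ and in each chart,
\begin{equation}\label{3.3}
Q^{-1}I\leq a\leq QI,\qquad|a_t(x)-a_t(y)|\leq Q\,\om(Q|x-y|)\ \text{ if }\ Q|x-y|\leq C_1^{-1}.
\end{equation}
We choose $c_0=1/(20C_1)$. Then for small $\ka$,
\begin{equation}\label{3.4}
Q\leq\sigma^{-1/10}\leq\ka^{-1/80}\quad\text{and}\quad Q^3\tau\ka^{1/2}\leq\ka^{1/3}.
\end{equation}

Next, we freeze the slow variable. Take finitely many smooth functions $\chi_j$, each supported in a subset of diameter at most $\ka^{1/4}$ of some chart, such that
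\begin{equation}\label{3.5}
\sum_j\chi_j^2=1\quad\text{and}\quad\sum_j|\nabla\chi_j|^2\leq C\ka^{-1/2}.
\end{equation}
All expressions with the index $j$ are computed in the chart of $\chi_j$. Pick a point $x_j$ in the support of $\chi_j$ and set $a_j=a_t(x_j)$, which depends only on time. By (\ref{3.3}) and (\ref{3.4}), on this support
\begin{equation}\label{3.6}
|a-a_j|\leq Q\sigma\quad\text{and}\quad a_j\leq(1+Q^2\sigma)a\leq2a.
\end{equation}
The function $z_j=\chi_j\vt$, extended by zero to $\bbR^d$, satisfies
\[
\partial_tz_j=\ka\dv(a_j\nabla z_j)+\ka\dv F_j-\ka G_j,
\]
where
\[
F_j=\chi_j(a-a_j)\nabla\vt-\vt\,a_j\nabla\chi_j\quad\text{and}\quad G_j=a\nabla\vt\cdot\nabla\chi_j.
\]
Let $w_j$ solve the frozen equation $\partial_tw_j=\ka\dv(a_j\nabla w_j)$ on $\bbR^d$ with $w_j(0)=\chi_j\te$, and put $e_j=z_j-w_j$. For a family $y=(y_j)$ write
\[
I(y)=\ka\sum_j\int_0^t\!\!\int_{\bbR^d}a_j\nabla y_j\cdot\nabla y_j.
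\]

The function $w_j(t)$ is the convolution of $w_j(0)$ with the centered Gaussian law of covariance $2\ka\int_0^ta_j$. Thus it is obtained from $w_j(0)$ by a Fourier multiplier $\mu$ with $0\leq\mu\leq1$. Since $(1-\mu)^2\leq1-\mu^2$, Plancherel's theorem and the energy identity for $w_j$ give
\begin{equation}\label{3.7}
\sum_j\|w_j(t)-w_j(0)\|^2\leq\sum_j\big(\|w_j(0)\|^2-\|w_j(t)\|^2\big)=2I(w).
\end{equation}
This inequality holds with no loss depending on the length of the interval.

It remains to estimate the error of freezing. Multiplying the equation for $e_j$ by $e_j$ and using $a_j\geq Q^{-1}I$, we get
\[
\frac d{dt}\|e_j\|^2+\ka\int a_j\nabla e_j\cdot\nabla e_j\leq\ka Q\|F_j\|^2+2\ka\|G_j\|\,\|e_j\|.
\]
Set
\[
E^2=\sup_{t'\leq t}\sum_j\|e_j(t')\|^2,\quad A=\ka Q\int_0^t\sum_j\|F_j\|^2,\quad A'=\ka^2\tau\int_0^t\sum_j\|G_j\|^2.
\]
We sum over $j$, integrate in time and apply the Cauchy--Schwarz inequality. As $e_j(0)=0$, both $E^2$ and $I(e)$ are at most $A+2E\sqrt{A'}$, whence $E^2+I(e)\leq C(A+A')$. Now $|\nabla\vt|^2\leq Q\,a\nabla\vt\cdot\nabla\vt$ and $\|\vt\|\leq\|\te\|$. Therefore (\ref{3.2}), (\ref{3.5}) and (\ref{3.6}) yield
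\[
A\leq Q^4\sigma^2\cD+CQ^3\tau\ka^{1/2}\|\te\|^2\quad\text{and}\quad A'\leq CQ^3\tau\ka^{1/2}\cD.
\]
Since $\cD\leq\|\te\|^2$, we conclude from (\ref{3.4}) that
\begin{equation}\label{3.8}
E^2+I(e)\leq C\cD+C\ka^{1/3}\|\te\|^2.
\end{equation}
Writing $\nabla z_j=\chi_j\nabla\vt+\vt\nabla\chi_j$ and using (\ref{3.5}) and (\ref{3.6}) again, we obtain also
\begin{equation}\label{3.9}
I(z)\leq2\cD+CQ\tau\ka^{1/2}\|\te\|^2.
\end{equation}
Finally, $I(w)\leq2I(z)+2I(e)$, and by (\ref{3.5}) and (\ref{3.7}),
\[
\|S_{0,t}\te-U_{0,t}\te\|^2=\|\vt_t-\te\|^2=\sum_j\|z_j(t)-z_j(0)\|^2\leq2E^2+4I(w).
\]
Together with (\ref{3.8}) and (\ref{3.9}) this proves Proposition \ref{prop3.1}. \qed

\section{Dissipation time}\label{sec4}

We now prove Theorem \ref{thm2.2}. The comparison with the solution without diffusion follows the pattern of \cite{CKRZ}, \cite{CDE} and \cite{FI}, with Proposition \ref{prop3.1} as the new input.

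Let $T=2|\log\ka|/\gamma$. Fix $s_0\geq0$ and a mean zero $\te$ with $\|\te\|=1$, and put
\[
\te_t=S_{s_0,t}\te\quad\text{and}\quad\cD=1-\|\te_{s_0+T+2}\|^2.
\]
By (\ref{2.1}) there are $s\in[s_0,s_0+1]$ and $t\in[s_0+T+1,s_0+T+2]$ such that
\begin{equation}\label{4.1}
2\ka\|\nabla\te_s\|^2\leq1\quad\text{and}\quad2\ka\|\nabla\te_t\|^2\leq1.
\end{equation}
Then (\ref{2.3}) gives $|\langle U_{s,t}\te_s,\te_t\rangle|\leq K\ka/2$, and so
\begin{equation}\label{4.2}
\|\te_t-U_{s,t}\te_s\|^2\geq2(1-\cD)-K\ka.
\end{equation}

Divide $[s,t]$ by points $s=t_0<t_1<\dots<t_N=t$ into $N=\lceil(T+2)/\tau\rceil$ equal parts. For small $\ka$ we have $1\leq\tau\leq CT$, whence $N\leq CT/\tau\leq C|\log\ka|$. Switching off the diffusion on one part at a time, we obtain the telescoping representation
\[
\te_t-U_{s,t}\te_s=\sum_{i=1}^NU_{t_i,t}\big(S_{t_{i-1},t_i}-U_{t_{i-1},t_i}\big)\te_{t_{i-1}}.
\]
The operators $U_{t_i,t}$ are unitary, and the energies dissipated on the $N$ parts add up to at most $\cD$. Hence by (\ref{3.1}) and the Cauchy--Schwarz inequality,
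\begin{equation}\label{4.3}
\|\te_t-U_{s,t}\te_s\|^2\leq CN\cD+CN^2\ka^{1/3}.
\end{equation}
Since $N^2\ka^{1/3}\to0$, it follows from (\ref{4.2}) and (\ref{4.3}) that $\cD\geq c/N$ for small $\ka$, uniformly in $s_0$ and $\te$. After $CN$ consecutive intervals of length $T+2$ the norm has been halved. Thus
\[
\td(\ka)\leq CN(T+2)\leq CT^2/\tau,
\]
which is the upper bound in (\ref{2.5}). If $\om(r)=Cr^\alpha$ then $\tau$ is of order $|\log\ka|$, and (\ref{2.6}) follows by iteration.

The lower bound is standard, and we include its proof for completeness. Fix a smooth mean zero $\te$ with $\|\te\|=1$, so that $\|\nabla U_{0,t}\te\|\leq Ce^{Lt}$. The difference $e=S_{0,t}\te-U_{0,t}\te$ satisfies
\[
\frac12\frac d{dt}\|e\|^2=-\ka\|\nabla e\|^2-\ka\langle\nabla U_{0,t}\te,\nabla e\rangle\leq\frac\ka4\|\nabla U_{0,t}\te\|^2.
\]
Hence $\|e\|^2\leq C\ka e^{2Lt}<1/4$ for $t\leq c|\log\ka|$, and $\|S_{0,t}\te\|>1/2$ for such $t$. This completes the proof of Theorem \ref{thm2.2}. \qed

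\section{A flow which moves the scalar but not the fluid}\label{sec5}

Here we work in $\bbR^4$ and denote by $B_\rho$ the ball of radius $\rho$ about the origin. Fix $\la>1$, the matrix
\[
\La=\diag(\la^{-1},\la,\la^{-1},\la),
\]
and a nonzero smooth function $\vf$ with zero mean supported in $B_1$. For a large integer $m$ set
\begin{equation}\label{5.1}
n=[m/\log m],\qquad w=\la^{-m},\qquad\ve=n^{-10}w,\qquad R=2w^{-2}.
\end{equation}
From now on the constants do not depend on $m$. Consider the equation
\begin{equation}\label{5.2}
\partial_t\vt+v\cdot\nabla\vt=\ve^2\sum_{i,j}a_{ij}(t)\partial_i\partial_j\vt,
\end{equation}
where $a(t)$ is a measurable symmetric matrix function with $C_0^{-1}I\leq a(t)\leq C_0I$.

By a \emph{path} we mean a compactly supported function $\vt(t,x)$ which has finitely many jumps in $t$ and which between them is Lipschitz in $(t,x)$ and $C^2$ in $x$. Its \emph{residual} is the difference of the two sides of (\ref{5.2}). Its \emph{defect} is the sum of the $L^2$-norms of the jumps plus the time integral of the $L^2$-norm of the residual.

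\begin{proposition}\label{prop5.1}
For all large $m$ there is a divergence free field $v$ on $[0,m]\times\bbR^4$, supported in $B_R$ and with a Lipschitz constant bounded independently of $m$, which has the following properties.

(i) The flow map of $v$ from time $0$ to time $m$ is the identity.

(ii) For every $a(t)$ as above there is a path supported in $B_R$ which leads from $\vf\circ\La^{-m}$ to $\vf\circ\La^m$ and has defect at most $C/n$. Here $C$ depends only on $\la$, $\vf$ and $C_0$.
\end{proposition}

The idea is as follows. Thin layers of fluid are rotated alternately by $\pi$ and by $-\pi$, in $n$ small steps. After each step the layers are squeezed so much that diffusion redistributes the scalar among them. For a diffusing particle the layer is then a fast variable, the successive angles behave as martingale differences with total variance $O(1/n)$, and the particle hardly moves. If we now undo the whole rotation at once, the fluid returns to its place while the scalar is turned by $\pi$. A commutator converts this half turn into the required linear map.

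It suffices to construct $v$ on an interval whose length lies between $m$ and $Cm$. A linear change of time then multiplies $v$ and $a$ by bounded factors.

We start with linear deformations. For a traceless diagonal matrix $H$ fix a smooth divergence free field $X_H$ which equals $Hx$ on $B_1$ and vanishes outside $B_2$. It can be taken as a combination of Hamiltonian fields in the planes $(x_i,x_j)$, with Hamiltonians $x_ix_j$ multiplied by a cutoff function. The fields
\[
X_{H,\rho}(x)=\rho X_H(x/\rho)
\]
have a Lipschitz constant independent of $\rho$. We use only $H=\log\La$, $H_1=\diag(-1,0,0,1)$ and $H_2=\diag(0,0,-1,1)$.

Let $\cR_\phi$ be the rotation by the angle $\phi$ in the $(x_1,x_2)$-plane about the point $o=(2,0,0,0)$, and let $J=\cR_\pi$. Below $\psi$ stands for either $\vf$ or $\vf\circ J$. Both are supported in the ball $O$ of radius $3$ about $o$. Suppose that $D_t$ are diagonal matrices with determinant $1$ and entries at least $w$, and that $v$ equals $\dot D_tD_t^{-1}x$ on the support of $\psi\circ D_t^{-1}$. Then only the second order term contributes to the residual of the path $\psi\circ D_t^{-1}$, and its norm is at most
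\begin{equation}\label{5.3}
C\ve^2w^{-2}=Cn^{-20}.
\end{equation}
All the paths below have supports of bounded volume at each time, so their $L^2$-norms are bounded by their supremum norms, up to a constant.

Next, we construct the half turn. Put
\[
D=\diag(w,w,w^{-1},w^{-1})\quad\text{and}\quad\ell=n^2w.
\]
Choose a smooth odd $1$-periodic function $\beta$ such that $|\beta|\leq\pi$, $|\beta'|\leq Cn^2$, $|\beta''|\leq Cn^4$, and $|\beta|=\pi$ outside a set of measure $n^{-2}$ in each period. Let $\chi$ be a fixed smooth function of $|x-o|$ which equals $1$ on $O$ and vanishes for $|x-o|\geq4$. Define
\begin{equation}\label{5.4}
V(x)=\beta(x_3/\ell)\,\chi(D^{-1}x)\,(-x_2,\ x_1-2w,\ 0,\ 0).
\end{equation}
The scalar factor is invariant under the rotations generated by the vector factor, so $V$ is divergence free. On the support of $V$ the vector factor has length at most $4w$, while the gradient of the scalar factor is at most $C/w$. Hence the Lipschitz constant of $V$ is bounded.

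In time $s$ the flow of $V$ carries $F=\psi\circ D^{-1}$ to
\[
F_s(x)=\psi\big(\cR_{-s\beta(x_3/\ell)}D^{-1}x\big).
\]
For $|s|\leq1$ the second derivatives of $F_s$ are at most $Cw^{-2}$, so the bound (\ref{5.3}) holds for the residual of this transport as well. By Taylor's formula,
\begin{equation}\label{5.5}
\big|F_{1/n}(x)-F(x)-n^{-1}\beta(x_3/\ell)G(x)\big|\leq Cn^{-2},
\end{equation}
where $G=\tilde\psi\circ D^{-1}$ and $\tilde\psi=\frac d{d\phi}(\psi\circ\cR_{-\phi})|_{\phi=0}$ does not depend on $m$.

Let $t_1=13\log n$. A \emph{cycle} consists in running $V/n$ for time $1$, then $X_{H_2,w^{-2}}$ for time $t_1$, and then $-X_{H_2,w^{-2}}$ for time $t_1$. Its flow map is the time $1/n$ map of $V$. We claim that over a cycle there is a path from $F$ to $F$ with defect at most $Cn^{-2}$.

In the first part of the cycle we transport $F$ to $F_{1/n}$ and jump to $F+n^{-1}\beta(x_3/\ell)G$. By (\ref{5.3}) and (\ref{5.5}) this costs at most $Cn^{-2}$. In the second part we count the time $t$ from its beginning, put $M_t=e^{tH_2}$ and take
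\begin{equation}\label{5.6}
\vt(t,x)=F(M_t^{-1}x)+n^{-1}\beta_t(e^tx_3/\ell)\,G(M_t^{-1}x).
\end{equation}
Here $\beta_t$ is the solution of the heat equation on the circle with initial value $\beta$, evaluated at the time
\[
b(t)=\ve^2\ell^{-2}\int_0^te^{2t'}a_{33}(t')\,dt'.
\]
For large $m$ the function (\ref{5.6}) is supported in $B_{5n^{13}/w}\subset B_{w^{-2}}$, where the field equals $H_2x$. The entries of $M_tD$ are at least $w$, so the derivatives of order $k\leq2$ of $F\circ M_t^{-1}$ and $G\circ M_t^{-1}$ are at most $Cw^{-k}$.

In the residual of (\ref{5.6}) the transport terms cancel, and the terms containing $\beta_t''$ cancel by the choice of $b$. The remaining terms are bounded by
\[
C\ve^2w^{-2}+C\ve^2\,e^t\ell^{-1}\sup|\beta_t'|\,w^{-1}\leq Cn^{-20}+Cn^{-7},
\]
since $\sup|\beta_t'|\leq\sup|\beta'|\leq Cn^2$. Moreover, $b(t_1)\geq cn^{-24}n^{26}=cn^2$ and $\beta$ has zero mean, so $\sup|\beta_{t_1}|\leq Ce^{-cn^2}$. At time $t_1$ we drop the second term of (\ref{5.6}) by a jump. In the third part of the cycle we transport $F\circ M_{t_1}^{-1}$ back to $F$. Adding up these contributions proves the claim.

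Now run $n$ cycles and then run $-V$ for time $1$. The resulting flow map is the identity, and the duration is $n(1+2t_1)+1\leq Cm$. We follow the path from $F$ to $F$ in each cycle, transport $F$ to $F_{-1}$, and jump to $\psi\circ J\circ D^{-1}$. The last two functions coincide wherever $|\beta(x_3/\ell)|=\pi$. They are supported in $DO$, whose extent in the $x_3$ direction is much larger than $\ell$, so they differ on a set of volume at most $Cn^{-2}$. Thus the last jump is at most $C/n$, and so is the total defect.

The field $X_{H_1,w^{-2}}$, run for time $2m\log\la$, carries $\psi\circ\La^m$ linearly to $\psi\circ D^{-1}$, and (\ref{5.3}) applies. We run it before the motion just described and run its negative afterwards. We call the whole motion the \emph{half turn}. It lasts at most $Cm$, its flow map is the identity, and it admits a path with defect at most $C/n$ which leads
\begin{equation}\label{5.7}
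\text{from}\quad\psi\circ\La^m\quad\text{to}\quad\psi\circ J\circ\La^m.
\end{equation}

Finally, let $Z=X_{\log\La,1/w}$, which vanishes outside $B_{2/w}$. The field $v$ consists of four stages:
\begin{enumerate}
\item the field $-Z$ for time $2m$;
\item the half turn;
\item the field $Z$ for time $2m$;
\item the half turn.
\end{enumerate}
The flow maps of the first and the third stages are mutually inverse, and those of the other two are the identity. This gives (i).

Since $\La^sB_1\subset B_{1/w}$ for $|s|\leq m$, the first stage carries $\vf\circ\La^{-m}$ linearly to $\vf\circ\La^m$. By (\ref{5.7}) the second stage leads to $\vf\circ J\circ\La^m$. This function is supported in $\{x_1\geq3/w\}$, where $Z=0$, so we keep it unchanged during the third stage. As $J^2$ is the identity, the fourth stage leads back to $\vf\circ\La^m$. The total defect is at most $C/n+Cmn^{-20}\leq C/n$, which proves (ii). \qed

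\section{The Lipschitz example}\label{sec6}

We prove Theorem \ref{thm2.3} by inserting small copies of the fields of Proposition \ref{prop5.1} along periodic orbits of a known mixing flow. This is done so that the time one map changes only by a H\"older conjugacy.

Let $\{x\}_*$ denote the distance from $x$ to $\bbZ$, and define maps of $\bbT^2=\bbR^2/\bbZ^2$ by
\[
T_1(x,y)=(x,\ y+q\{x\}_*),\qquad T_2(x,y)=(x+q\{y\}_*,\ y),\qquad f_0=T_2\circ T_1.
\]
We use the following theorem of Elgindi, Liss and Mattingly \cite{ELM}, written in different coordinates. \emph{If $q$ is a sufficiently large even integer, then the correlations of $C^1$ functions under $f_0$ decay exponentially with respect to the Lebesgue measure, with a bound $Ce^{-ck}$ times the product of their $C^1$-norms at time $k$.} Fix such a $q\geq8$. Integrating over one factor at a time, we see that $f=f_0\times f_0$ on $\bbT^4$ has the same property. The two shears give a Lipschitz field which produces the map $f$ during the time interval $[0,\frac12]$. We call it the base field.

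First we choose the periodic orbits. For $m\geq1$ let $c_j=3$ if $4m$ divides $j$, and $c_j=1$ otherwise. The map
\[
(\xi_j)\mapsto\big((c_j+\xi_{j+1}-\xi_{j-1})/q\big)
\]
is a contraction of $[0,\frac12]^\bbZ$. Its fixed point $(\xi_j)$ is $4m$-periodic and satisfies $|\xi_j-c_j/q|\leq1/(2q)$. In particular, all $\xi_j$ are at a distance at least $1/(2q)$ from $0$ and from $\frac12$. Since $\xi_{j-1}+q\xi_j=\xi_{j+1}$ mod $1$, the points $(\xi_{2i},\xi_{2i-1})$ form an orbit of $f_0$ of period $2m$.

Let $p_i=p_{m,i}\in\bbT^4$ be the point whose two components both equal $(\xi_{2i},\xi_{2i-1})$. On a neighborhood of $p_i$ whose size does not depend on $m$ and $i$ the base flow is affine. The derivative of $f_0$ there is the symmetric positive matrix
\[
\begin{pmatrix}1+q^2&q\\ q&1\end{pmatrix}.
\]
Hence, in a fixed orthonormal frame and in coordinates centered at $p_{i-1}$ and $p_i$, the map $f$ is the matrix $\La$ of Section \ref{sec5} for some $\la>1$.

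Consider the points $p_{m,i}$ and $p_{m',i'}$ with $m\leq m'$, where either $m<m'$ or $i\ne i'$ mod $2m$. The corresponding sequences $c_{2(i+k)}$ differ for some $0\leq k<4m$, and so the $k$-th iterates of the two points are at least $1/q$ apart. As $f$ is Lipschitz, the points themselves are at least $e^{-Cm}$ apart. Thus we can fix $C_2$ so that the balls of radius $\rho_m=e^{-C_2m}$ about all the points $p_{m,i}$ are pairwise disjoint and the base flow is affine on them.

Next, we stop the fluid near the orbit for $m$ periods and let it catch up during the following $m$ periods. Let $m$ be large and put
\[
r=e^{-C_3m},\qquad\Gamma=3\la^4,\qquad R_j=\Gamma^{m+1-j}Rr\quad(1\leq j\leq m),\qquad\varrho=2\la^2R_1,
\]
where $R$ is given by (\ref{5.1}). The constant $C_3$ is chosen so large that
\begin{equation}\label{6.1}
\la^{2m+2}\varrho\leq\rho_m.
\end{equation}
We call the ball $B_{Rr}$ the core. Let $b_j^s$ be the flow of $X_{\log\La,R_j}$ and set
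\[
\gamma_j^s=b_j^{-s}\La b_j^s\La^{-1}\quad(0\leq s\leq1),\qquad b_j=b_j^1,\qquad\gamma_j=\gamma_j^1.
\]
Near the origin $b_j^s=\La^s$, and outside $B_{2R_j}$ it is the identity. It follows that $\gamma_j^s$ is the identity outside the annulus
\[
A_j=\{\la^{-3}R_j\leq|x|\leq2\la R_j\}.
\]
These annuli are disjoint, and the isotopies $\gamma_j^s$ are rescaled copies of a single one. Hence any number of them can be run simultaneously by a divergence free field with a bounded Lipschitz constant.

Put $h_0=\mathrm{id}$ and $h_i=b_i^{-1}\cdots b_1^{-1}$. The map $b_i$ commutes with $\gamma_j$ for $j<i$, because their supports are disjoint. By induction,
\begin{equation}\label{6.2}
h_i\La h_i^{-1}=\gamma_i\cdots\gamma_1\La.
\end{equation}
For $1\leq i\leq m$ define
\[
k_i=b_i^{-1}\gamma_{i-1}\cdots\gamma_1\quad\text{and}\quad k_{2m+1-i}=b_i\gamma_i\cdots\gamma_1.
\]
By (\ref{6.2}) we have $k_i\La=h_i\La h_{i-1}^{-1}$ and $k_{2m+1-i}\La=h_{i-1}\La h_i^{-1}$. Therefore
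\begin{equation}\label{6.3}
(k_{2m}\La)\cdots(k_1\La)=\La^{2m}.
\end{equation}
Each $k_i$ is produced in time $\frac12$ by a divergence free field supported in $B_{2\la R_1}$ with a bounded Lipschitz constant. We first run the required isotopies $\gamma_j^s$ and then the flow $b_j^{\pm s}$. On the image of the core under $\La$ this motion is linear. On the core, $k_i\La$ is the identity for $i\leq m$ and equals $\La^2$ for $i>m$.

Let $u^1$ be the $1$-periodic field which equals the base field on $[0,\frac12]$ and which on $[\frac12,1]$ produces $k_i$ in the ball about $p_{m,i}$, for all large $m$ and all $1\leq i\leq2m$. The supports are disjoint, so $u^1$ is a Lipschitz field. Denote its flow from time $0$ by $\Psi_t$. For $0\leq t\leq1$ the map $\Psi_t$ is affine on the core about each $p_{m,i}$, and its linear part is uniformly bounded together with its inverse.

Now take the field $v$ of Proposition \ref{prop5.1}. For $1\leq i\leq m$ and $0\leq t\leq1$ place the field $r\,v(i-1+t,x/r)$ in the core about $p_{m,i-1}$ and push it forward by $\Psi_t$. We add all these fields, for all large $m$, to $u^1$ and extend the sum periodically in time. The added fields are divergence free, have bounded Lipschitz constants and at each time have disjoint supports. Hence we obtain a time periodic Lipschitz field, which is the required field $u$.

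Let us verify Assumption \ref{ass2.1}. Denote by $g_i$ the flow map of $r\,v(t,x/r)$ from time $i-1$ to time $i$ if $i\leq m$, and put $g_i=\mathrm{id}$ for $i>m$. In coordinates centered at $p_{i-1}$ and $p_i$ the time one map $\tilde f$ of $u$ is
\[
f_i=k_i\La g_i,
\]
which equals $\La$ outside $B_\varrho$. Away from these small balls $\tilde f=f$. For $i\leq m$ the map $k_i\La$ is the identity on the core, so it commutes with all the maps $g_j$. By Proposition \ref{prop5.1}(i) and (\ref{6.3}),
\[
f_{2m}\cdots f_1=\La^{2m}.
\]
Set $\eta_i=f_i\cdots f_1\La^{-i}$. These maps preserve the volume, are the identity outside $B_{\la^{2m}\varrho}$, have Lipschitz constants at most $e^{Cm}$, and satisfy
\begin{equation}\label{6.4}
\eta_0=\eta_{2m}=\mathrm{id}\quad\text{and}\quad\eta_i\La=f_i\eta_{i-1}.
\end{equation}

Let $\eta:\bbT^4\to\bbT^4$ be equal to $\eta_i$ in the ball of radius $\rho_m$ about $p_{m,i}$, for all large $m$ and all $i$, and to the identity elsewhere. It is a volume preserving bijection, and by (\ref{6.1}) and (\ref{6.4}) we have $\eta\circ f=\tilde f\circ\eta$. For $x$ and $y$ in one of these balls,
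\[
|\eta(x)-\eta(y)|\leq\min\big(e^{Cm}|x-y|,\,2e^{-C_2m}\big)\leq C|x-y|^\delta,
\]
with $\delta>0$ independent of $m$. Since $\eta$ is the identity on the boundaries of the balls and outside them, it is H\"older continuous on $\bbT^4$.

The correlations of $C^1$ functions $\psi_1,\psi_2$ under $\tilde f$ are the correlations of the H\"older functions $\psi_1\circ\eta,\psi_2\circ\eta$ under $f$. By the observation following Assumption \ref{ass2.1} they decay exponentially, and then so do the correlations of $H^1$ functions under $\tilde f$. The flow maps of $u$ over times at most $1$ are uniformly bi-Lipschitz, so (\ref{2.3}) follows for all real $t\geq s\geq0$.

It remains to estimate the dissipation time. Let
\[
\ka_m=r^2\ve^2=e^{-2C_3m}\la^{-2m}n^{-20}.
\]
This sequence decreases, the ratios $\ka_m/\ka_{m+1}$ are bounded, and $|\log\ka_m|$ is of order $m$. Given a small $\ka$, choose $m$ with $\ka_{m+1}<\ka\leq\ka_m$. Consider the mean zero function $\te$ supported in the core about $p_0$ and defined by
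\[
\te(p_0+rx)=\vf(\La^{-m}x).
\]

For $0\leq t\leq m$ and $x\in B_R$ we have $\Psi_t(p_0+rx)=p(t)+rN_tx$, where the matrices $N_t^{\pm1}$ are bounded and $N_t=I$ at integer times. In the moving coordinates $x$ the equation (\ref{1.1}) becomes (\ref{5.2}) with
\[
a(t)=(\ka/\ka_m)N_t^{-1}N_t^{-\top}.
\]
Proposition \ref{prop5.1}(ii) provides a path from $\vf\circ\La^{-m}$ to $\vf\circ\La^m$, and we regard it as a function on $\bbT^4$ extended by zero.

For $m\leq t\leq2m$ we continue this path by transport. At the time $m+i$ it equals $\vf\circ\La^{m-2i}$ in the rescaled coordinates about $p_{m+i}$. Thus at integer times it is supported in the core, the flow is affine on its support, and the bound (\ref{5.3}) applies to its residual. At the time $2m$ it returns to $\te$.

The change of coordinates multiplies all $L^2$-norms by the same factor $r^2$. So we have an approximate solution of (\ref{1.1}) from $\te$ to $\te$ whose defect is at most $C\|\te\|/n$. The operators $S_{s,t}$ are contractions, and Duhamel's formula gives
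\begin{equation}\label{6.5}
\|S_{0,2m}\te-\te\|\leq C_4\|\te\|/n
\end{equation}
for some constant $C_4$. By periodicity $S_{0,2mj}=S_{0,2m}^j$, whence
\[
\|S_{0,2mj}\te-\te\|\leq C_4j\|\te\|/n.
\]
For $j=[n/(4C_4)]$ this yields $\|S_{0,2mj}\te\|\geq\frac34\|\te\|$. As the norm of a solution does not increase, we conclude that
\[
\td(\ka)\geq2mj\geq c\,m^2/\log m,
\]
which is (\ref{2.7}). Theorem \ref{thm2.3} is proved. \qed

\section{Concluding remarks: mixing uniformly in the diffusivity}\label{sec7}

A property stronger than Assumption \ref{ass2.1} is that (\ref{2.3}) holds with $S_{s,t}$ in place of $U_{s,t}$ and with constants independent of $\ka$ (cf. \cite{BBP}). It implies $\td(\ka)=O(|\log\ka|)$ at once, since for the times chosen in (\ref{4.1}) it gives
\[
\|\te_t\|^2=\langle S_{s,t}\te_s,\te_t\rangle\leq K\ka/2.
\]
Hence Theorem \ref{thm2.3} shows also that exponential mixing of a time periodic Lipschitz field need not survive the addition of a small diffusion. For smooth fields our argument does not decide this question, because the decay rate in (\ref{2.6}) still depends on $\ka$.

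We also leave open three points concerning sharpness. The bound (\ref{2.7}) falls short of the general upper bound by the factor $\log|\log\ka|$. The construction needs spare directions to compensate for the squeezing, and we do not have it in dimensions two and three. Finally, we do not know whether the upper bound in (\ref{2.5}) is optimal for moduli of continuity weaker than H\"older.

\end{document}
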